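\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\zz}{\mathfrak z}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diam}{diam}

\title[From Brownian hard spheres to cross-diffusion]{From Brownian hard spheres to cross-diffusion: a gradient flow structure at every order in the volume fraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper gives a rigorous derivation of the cross-diffusion system that Bruna and Chapman obtained by matched asymptotics for a mixture of Brownian hard spheres. We work on the torus in dimension $d\ge2$, with arbitrary size ratio, diffusivities and smooth potentials, and on any bounded time interval. The number of particles of size $\e$ may be as large as $\e^{\kappa-d}$, for any $\kappa>0$. We also derive all higher-order terms in the volume fraction, and prove that they combine into a gradient flow of the hard-sphere free energy with a symmetric mobility. The loss of the gradient flow structure for unequal particles, observed by Bruna, Burger, Ranetbauer and Wolfram, is therefore caused by truncation alone. The proof rests on a cluster expansion of the backward Kolmogorov equation and on a Lyapunov function that rules out large clusters of spheres.
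\end{abstract}

\maketitle

\section{Introduction}

Colloidal suspensions, crowded cell populations and ions in solution consist of diffusing particles that cannot overlap. The basic microscopic model for such systems is a collection of Brownian hard spheres. At the macroscopic level one expects nonlinear diffusion for one species and cross-diffusion for several. Bruna and Chapman \cite{BC1,BC2} computed the first correction in the volume fraction by matched asymptotic expansions; related two-body calculations are classical in colloid science, see e.g. \cite{Bat}. Their derivation is formal. It neglects encounters of three or more particles and assumes that distant particles are independent.

Since the particle system is reversible, its continuum description should have the form
\begin{equation}\label{gf}
\partial_t\rho=\nabla\cdot\big(M(\rho)\nabla E'(\rho)\big),\qquad \rho=(r,b),
\end{equation}
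with an entropy $E$ and a symmetric mobility $M$. Bruna, Burger, Ranetbauer and Wolfram \cite{BBRW} found that the system of \cite{BC2} has this form, for the natural $E$ and $M$, only if the two species have equal size and diffusivity. In general it differs from \eqref{gf} by terms of higher order, and they called it an \emph{asymptotic gradient flow}. They also remarked that the complete expansion seemed out of reach. This leaves two questions. Does the cross-diffusion system describe the particles? And is it the truncation of a gradient flow that describes them to every order?

The system was analyzed further in \cite{ABC}. In \cite{BBC} the matched asymptotics were carried out on a variational scheme; the validity of that expansion is stated there as an open problem, already for two particles. Rigorous limits are known for hard rods on the line \cite{Rost,GNP}, for two species of locally interacting Brownian motions in one dimension \cite{Seo}, for moderate interactions \cite{CDJ}, and for lattice models by the non-gradient method \cite{Var,Qua,FGW}. Density expansions of the equilibrium diffusion matrix were proved in \cite{GGMN} for continuum models that are reversible for a Poisson measure. Corrections in the volume fraction have also been justified for suspensions in a Stokes fluid \cite{Due}. None of these works covers hard spheres in $d\ge2$. A mixture of hard spheres is a non-gradient system, and spheres can jam at arbitrarily low density \cite{Kah}, which obstructs the spectral gap estimates behind the usual method. An expansion in the number of collisions fails too, because this number is unbounded in the regime of interest.

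In this paper we answer both questions affirmatively, whenever the volume fraction is at most some positive power of the particle size. The power may be arbitrarily small. To our knowledge this is the first rigorous derivation of the system of \cite{BC2}. The proof has three steps. First we show that each additional particle contributes a factor of almost $\e^d$ to the cumulants of the backward equation, although the probability of meeting that particle is much larger. Next we use these cumulants to build a Lyapunov function, which shows that large clusters do not form. Finally we identify the expansion by testing it against local equilibria. Several ingredients are borrowed. Cumulants of observables appear in kinetic theory \cite{GG} and in the duality method of \cite{BDJ}. We also use Ruelle's algebraic form of the Mayer expansion \cite{Rue}, the compactness method of \cite{AL}, and resolvent correctors in the spirit of \cite{KV,Var}.

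Section \ref{sec:model} presents the model and the main result. Section \ref{sec:fixed} contains the estimates for a fixed number of particles, and Section \ref{sec:full} transfers them to the full system. In Section \ref{sec:gf} we construct the mobility and complete the proof.

\section{The mathematical model}\label{sec:model}

\subsection{The particle system}
Let $\T=(\mathbb R/\mathbb Z)^d$ with $d\ge2$. A particle of color $\sigma\in\{r,b\}$ has diffusivity $D_\sigma>0$ and diameter $\e_\sigma$, and feels a smooth potential $V_\sigma$. As in \cite{BBRW} we put $\e_{br}=(\e_r+\e_b)/2$ and write $\e_r^d=a_r\e^d$, $\e_b^d=a_b\e^d$, $\e_{br}^d=a_{br}\e^d$ with fixed $a_r,a_b>0$. We regard a particle as a point of $\X=\T\times\{r,b\}$, so integrals over $\X$ include a sum over colors.

For a finite set $S$ of particles with given colors, let
\[
\Omega_S=\{x\in\T^S:\ |x_i-x_j|>(\e_i+\e_j)/2\ \text{ for } i\ne j\},
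\]
and let $\chi_S$ be its indicator function. The positions solve
\begin{equation}\label{sde}
dX_i=\sqrt{2D_i}\,dW_i-D_i\nabla V(X_i)\,dt+D_i\sum_{j\ne i}\frac{X_i-X_j}{|X_i-X_j|}\,dl_{ij},
\end{equation}
where the local time $l_{ij}=l_{ji}$ grows only when $i$ and $j$ touch. This is the reflection with zero normal probability flux used in \cite{BC2}. The generator $L_S$ and the semigroup $P^S_t$ are those of the form
\[
\int_{\Omega_S}\nabla u\cdot D\nabla v\,d\mu,\qquad D=\operatorname{diag}(D_i),\quad d\mu=\prod_ie^{-V(x_i)}dx_i .
\]
In Euclidean space \eqref{sde} has a pathwise unique strong solution \cite{ST,Fra}. By localization the same holds on $\T$ until a chain of touching spheres reaches diameter $1/4$. We freeze the process at that time. Theorem \ref{thm:cluster} will show that any other continuation gives the same results.

The number of particles will be of order $n$, where
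\begin{equation}\label{regime}
1\le n\le\e^{\kappa-d},\qquad \phi:=n\e^d\le\e^\kappa ,
\end{equation}
and $\kappa\in(0,1]$ is fixed. Thus $\phi$ is proportional to the volume fraction. Every admissible configuration has at most $C\e^{-d}$ particles.

We write $F\lesssim G$ if $F\le CG$ for small $\e$, and $F\prec G$ if $F\lesssim\e^{-\eta}G$ for every $\eta>0$. A quantity is $O(\e^\infty)$ if it is $\lesssim\e^Q$ for every $Q$. Constants may depend on the data, on fixed exponents and on the fixed number of particles in a subsystem. They never depend on $\e$ or $n$.

\subsection{Gibbs states and entropy}
The Gibbs state with activity $z:\X\to(0,\infty)$ gives the weight $Z^{-1}\chi\,z^{\otimes N}dx/N!$ to configurations of $N$ particles. We denote its expectation by $\E_z$ and its correlation functions by $\rho^z_N$. Define $\check\chi$ recursively by $\sum_{B\subset S}\check\chi_{S\setminus B}\chi_B=1_{S=\emptyset}$, and set
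\begin{equation}\label{theta}
\Theta_{A,S}=\sum_{A\subset B\subset S}\check\chi_{S\setminus B}\,\chi_B .
\end{equation}
Then $\Theta_{S,S}=\chi_S$ and $|\Theta_{A,S}|\lesssim\chi_A$. Moreover, $\Theta_{A,S}$ vanishes unless every particle of $S$ is joined to $A$ by a chain of overlapping spheres. Indeed, $\chi$ and $\check\chi$ factorize over groups that do not overlap each other, and a nonempty group disjoint from $A$ contributes the factor zero to \eqref{theta}.

We use the following standard facts, see \cite[Ch.~4]{Rue} and \cite{PU}. There is $c_0>0$ such that, for complex $z$ with $\e^d\|z\|_\infty\le c_0$, we have $Z\neq0$ and
\begin{equation}\label{mayer}
\rho^z_{|A|}(x_A)=z^{\otimes A}\sum_{j\ge0}\frac1{j!}\int_{\X^j}\Theta_{A,A\sqcup[j]}\,z^{\otimes j},\qquad
\int_{\X^j}|\Theta_{A,A\sqcup[j]}|\le j!\,C^{|A|}(C\e^d)^j .
\end{equation}
By the tree-graph bound, the truncated correlation functions satisfy
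\begin{equation}\label{ursell}
|\rho_N^{z,\mathrm{tr}}(x)|\lesssim\|z\|_\infty^N\,e^{-\diam x/(C\e)} .
\end{equation}
For $y\in\T$ write $|x-y|=\max_i|x_i-y|$, and let $z(y)$ be the constant activity $(z_r(y),z_b(y))$. If $\|z\|_{W^{1,\infty}}\lesssim n$, then \eqref{mayer} gives
\begin{equation}\label{freeze}
|\rho_N^z(x)-\rho_N^{z(y)}(x)|\lesssim n^N(\phi\e+|x-y|).
\end{equation}
In $\mathbb R^d$, the constant activity that produces a small density $\rho=(r,b)$ is given by the convergent virial series
\[
\zz_\sigma(\rho)=\rho_\sigma\exp\Big(\sum_{j\ge1}\e^{dj}\partial_\sigma e_j(\rho)\Big),\qquad e_1=\frac\alpha2\big(a_rr^2+2a_{br}rb+a_bb^2\big).
\]
Here $e_j$ is a homogeneous polynomial of degree $j+1$, and $\alpha$ is the volume of the unit ball. The Mayer coefficients of $\T$ and of $\mathbb R^d$ agree up to order $c/\e$. Hence $\zz(\rho)$ produces the density $\rho+O(\e^\infty)$ on $\T$. The entropy of order $m$ is
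\[
E^{(m)}(\rho)=\int_\T\sum_\sigma\rho_\sigma(\log\rho_\sigma-1+V_\sigma)+\sum_{j=1}^m\e^{dj}e_j(\rho)\,dx .
\]

\subsection{The cross-diffusion systems and the main result}
The system of \cite{BC2}, as written in \cite{BBRW}, consists of
\begin{equation}\label{bc}
\partial_tr=D_r\nabla\cdot\Big[(1+\alpha\e_r^dr)\nabla r+r\nabla V_r+\e_{br}^d\big(\beta_rr\nabla b-\gamma_rb\nabla r+rb\nabla(\gamma_bV_b-\gamma_rV_r)\big)\Big]
\end{equation}
and the equation with the colors exchanged, where $\gamma_\sigma=\frac{\alpha}{d-1}\frac{D_\sigma}{D_r+D_b}$, $\beta_r=\alpha+\gamma_b$ and $\beta_b=\alpha+\gamma_r$. Given matrices $M_j(\rho)$, we consider the gradient flows
\begin{equation}\label{gfm}
\partial_t\rho=\nabla\cdot\big(M^{(m)}(\rho)\nabla E^{(m)\prime}(\rho)\big),\qquad M^{(m)}=\sum_{j=0}^m\e^{dj}M_j .
\end{equation}
The \emph{truncation} of \eqref{gfm} is obtained by deleting the terms with a factor $\e^{dj}$, $j>m$, from the flux. It is an asymptotic gradient flow of order $m$ in the sense of \cite{BBRW}. As observed there, \eqref{bc} is the truncation for $m=1$ and
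\begin{equation}\label{M01}
M_0=\begin{pmatrix}D_rr&0\\0&D_bb\end{pmatrix},\qquad
M_1=a_{br}\,rb\begin{pmatrix}-D_r\gamma_r&D_r\gamma_b\\D_b\gamma_r&-D_b\gamma_b\end{pmatrix}.
\end{equation}

Fix $T>0$ and a smooth function $p^0>0$ on $\X$. If the entries of $M_j$ are homogeneous polynomials of degree $j+1$, the equation for $p=\rho/n$ contains only the parameter $\phi$. At $\phi=0$ it is a pair of linear Fokker--Planck equations. For small $|\phi|$, the implicit function theorem in parabolic H\"older spaces therefore gives a positive classical solution on $[0,T]$ with $p(0)=p^0$. It is smooth in $(\phi,t,x)$. Its Taylor coefficients in $\phi$ up to order $m$ are the same for \eqref{gfm}, for its truncation, and for all systems of higher order. We always mean this solution.

\begin{theorem}[Derivation at every order]\label{thm:main}
There are symmetric $2\times2$ matrices $M_j(\rho)$, $j\ge0$, depending only on $d$, $D_\sigma$ and $a_\sigma$, with the following properties. The entries of $M_j$ are homogeneous polynomials of degree $j+1$, and $M_0,M_1$ are given by \eqref{M01}. Each $M^{(m)}$ is positive definite if $r,b>0$ and $\e^d(r+b)$ is small.

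Let $m\ge1$, assume \eqref{regime}, and start \eqref{sde} from the Gibbs state with activity $\zz(np^0)$. Let $np$ solve \eqref{gfm}, or its truncation, with $p(0)=p^0$. Then, uniformly in $t\le T$ and $\|\psi\|_{W^{1,\infty}(\X)}\le1$,
\begin{align}
\Big|\E\,\frac1n\sum_i\psi(X_i(t))-\int_\X\psi\,p(t)\Big|&\lesssim\phi\,\big(\phi^m+\e^{1/(10d)}\big),\label{mean}\\
\E\,\Big|\frac1n\sum_i\psi(X_i(t))-\int_\X\psi\,p(t)\Big|^2&\lesssim\phi^{2m+2}+\e^{1/(10d)}+\frac1n .\label{lln}
\end{align}
\end{theorem}

For $m=1$ the error in \eqref{mean} is $o(\phi)$ throughout the range \eqref{regime}, so the nonlinear terms of \eqref{bc} are justified. If $\phi=\e^\kappa$ with $\kappa\le1/(10dm)$, the error is $O(\phi^{m+1})$ and all $m$ corrections are justified. The datum $p^0$ need not be close to equilibrium. At first order the initial state need not be a Gibbs state either, and the particle numbers may be deterministic.

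\begin{corollary}[Chaotic initial data]\label{cor}
Assume \eqref{regime}. Let the correlation functions of the initial law satisfy $\rho_N^{\rm in}\le(C_0n)^N$ for all $N$, and
\[
|\rho_1^{\rm in}-np^0|\le C_0n\phi\e^\kappa,\qquad|\rho_2^{\rm in}-n^2\chi\,p^0\otimes p^0|\le C_0n^2\e^\kappa .
\]
If $np$ solves \eqref{bc}, the left-hand side of \eqref{mean} is $\lesssim\phi\,(\e^{\kappa/2}+\e^{1/(10d)})$.
\end{corollary}

\section{Cumulant estimates for a fixed number of particles}\label{sec:fixed}

In this section $|S|$ is bounded and $\bar d=d|S|$. For a function $H$ on $\T^S$ let
\[
[H](x)=\Big(\frac1{|B(x,\e)|}\int_{B(x,\e)}|H|^2\Big)^{1/2}.
\]
Functions on $\Omega_S$, and their gradients, are extended by zero in this formula.

\subsection{Geometry of the configuration space}

\begin{lemma}[Extension and heat kernel]\label{lem:ext}
There is a linear extension $v\mapsto\tilde v$ from $H^1(\Omega_S)$ to $H^1(\T^S)$ such that, for all $x$,
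\[
\|\tilde v\|_{L^2(B(x,\e))}\lesssim\|v\|_{L^2(\Omega_S\cap B(x,C\e))},\qquad
\|\nabla\tilde v\|_{L^2(B(x,\e))}\lesssim\|\nabla v\|_{L^2(\Omega_S\cap B(x,C\e))}.
\]
For $t\le1$ the kernel of $P_t^S$ is $\lesssim t^{-\bar d/2}e^{-c|x-x'|^2/t}$, and
\begin{equation}\label{exit}
\PP_x\Big(\sup_{s\le t}|X(s)-x|>R\Big)\lesssim e^{-cR^2/t}.
\end{equation}
\end{lemma}

\begin{proof}
Fix a large constant $C_1$ and let $x\in\overline{\Omega}_S$. By the pigeonhole principle there is $R\in[C_1\e,C\e]$ such that no distance $|x_i-x_j|$ lies in $[R,10C_1R]$. Then $|x_i-x_j|<R$ is an equivalence relation. Dilate each class about one of its members, by a factor that grows from $1$ to $C_1$. The configuration moves with speed $\lesssim\e$, distances within a class grow at a rate $\gtrsim\e$, and different classes stay far apart. The direction of this motion is thus uniformly transversal to every face of $\partial\Omega_S$ that meets $B(x,c\e)$. In this ball $\Omega_S$ is therefore an epigraph with bounded Lipschitz constant.

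After the dilation the spheres are widely separated. As $d\ge2$, they can then be moved one at a time, around the others, to any well separated vacant positions at distance $O(\e)$. Two points of $\Omega_S$ at distance $O(\e)$ can be brought in this way to the same configuration. Hence the corresponding charts are joined by a bounded number of overlapping balls of radius $c\e$ contained in $\Omega_S$. Chaining the local Poincar\'e inequalities gives
\[
\inf_{a\in\mathbb C}\|v-a\|_{L^2(\Omega_S\cap B(x,2C_1\e))}\lesssim\e\|\nabla v\|_{L^2(\Omega_S\cap B(x,C\e))}\qquad(x\in\T^S).
\]
The complement of $\Omega_S$ fills a fraction $\lesssim(\e/R)^d$ of any ball of radius $R$. This is at most one half if $R=C_1\e$.

We now proceed as in \cite{ACDP}. Take a partition of unity $(\zeta_l)$ subordinate to balls $B(x_l,c\e)$, and let $m_l$ be the mean of $v$ on $\Omega_S\cap B(x_l,C_1\e)$. Extend $v-m_l$ to a function $v_l$ on $B(x_l,c\e)$ by reflection in the chart, with $v_l=0$ if this ball misses $\Omega_S$. Then $\tilde v=\sum_l\zeta_l(m_l+v_l)$ has the stated properties.

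The extension transfers Nash's inequality from $\T^S$ to $\Omega_S$ with a uniform constant. Davies' method \cite[Sec.~3.2]{Dav} gives the Gaussian bound. It holds at every point, since the kernel of a Lipschitz domain is continuous up to the boundary \cite{BH}. Estimate \eqref{exit} follows from it by the strong Markov property.
\end{proof}

\subsection{The resolvent}
Let $|\lambda|\ge1$ and $|\arg\lambda|\le3\pi/4$. All estimates will be uniform in $\lambda$. Set
\[
\cB_S(w,v)=\int_{\Omega_S}(\lambda wv+\nabla w\cdot D\nabla v)\,d\mu,\qquad
\cD v=(|\lambda|^{1/2}v,\nabla v),\qquad\varrho=\max(\e,|\lambda|^{-1/2}).
\]
The form is symmetric, and $|\cB_S(v,\bar v)|\gtrsim\|\cD v\|_{L^2}^2$. We call $v$ a solution in a ball if $\cB_S(v,\cdot)$ vanishes on all functions of $H^1(\Omega_S)$ supported in that ball.

\begin{lemma}\label{lem:decay}
Fix $q$ and $C_1$. If $v$ is a solution in $B(x,R)$, where $C_1\e\le R\lesssim1$, then
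\[
\|\cD v\|_{L^2(B(x,C_1\e))}\prec(\e/R)^{\bar d/2}(1+R/\varrho)^{-q}\,\|\cD v\|_{L^2(B(x,R))}.
\]
\end{lemma}

\begin{proof}
Testing with $\zeta^2\bar v$ gives $\int\zeta^2|\cD v|^2\lesssim|\lambda|^{-1}\int|\nabla\zeta|^2|\cD v|^2$. With nested cut-offs between the radii $R/2$ and $R$, this gains any fixed power of $\varrho/R$. So it suffices to treat $R\le\varrho$.

We claim that there is $C_*$ with the following property. For each $\theta\in(0,1/4)$ there is $\iota>0$ such that
\[
\int_{B(x,\theta R)}|\cD v|^2\le C_*\theta^{\bar d}\int_{B(x,R)}|\cD v|^2\qquad\text{if }\ \e/\iota\le R\le\iota|\lambda|^{-1/2}.
\]
Choosing $\theta$ with $C_*\le\theta^{-\eta}$ and iterating then proves the lemma.

To prove the claim, take any sequence of solutions with $\iota\to0$. Rescale to the unit ball and normalize $\|\cD v\|_{L^2(B_1)}=1$. The rescaled $\e$ and $\lambda$ tend to zero, $\chi_S\to1$ in measure, and along a subsequence the density of $\mu$ tends to a constant. Let $a$ be the mean of $\tilde v$ on $B_{3/4}$. By Lemma \ref{lem:ext}, $|\lambda|^{1/2}|a|\lesssim1$, and a subsequence of $\tilde v-a$ converges weakly in $H^1(B_{3/4})$ and strongly in $L^2(B_{3/4})$. The limit solves $\nabla\cdot D\nabla v_\infty=0$, so $|\nabla v_\infty|\lesssim1$ on $B_{1/2}$. Test the equation with $\zeta^2$ times the conjugate of $v-a-v_\infty(0)$. The term containing $\lambda$ tends to zero, and we obtain
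\[
\limsup\int_{B_\theta}|\nabla v|^2\lesssim\theta^{-2}\int_{B_{2\theta}}|v_\infty-v_\infty(0)|^2\lesssim\theta^{\bar d}.
\]
Also $\limsup|\lambda|\int_{B_\theta}|v|^2\lesssim\theta^{\bar d}$. The constants depend neither on $\theta$ nor on the sequence, which proves the claim.
\end{proof}

We use three convolution kernels, where $\bar d$ is always the dimension of the torus on which they act:
\[
\Gamma_0(x)=(\e+|x|)^{-\bar d},\qquad\Gamma(x)=\Gamma_0(x)(1+|x|/\varrho)^{-q},\qquad\Gamma_1(x)=|x|^{1-\bar d}.
\]
Note that $\int\Gamma_0\lesssim\log(1/\e)$, $\Gamma_0*\Gamma_0\prec\Gamma_0$ and $\Gamma*\Gamma\prec\Gamma$. Integrating $\Gamma_0$ or $\Gamma_1$ over some, but not all, of the particles gives at most a constant times the same kernel in the remaining variables.

\begin{lemma}[Kernel bound]\label{lem:kernel}
Let $H\in L^2(\T^S)$, and suppose that $\cB_S(w,v)=\int_{\T^S}H\cdot\cD\tilde v\,dx$ for all $v\in H^1(\Omega_S)$. Then $[\cD w]\prec\Gamma*[H]$ for every fixed $q$.
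\end{lemma}

\begin{proof}
By linearity we may assume that $H$ is supported in a cube of diameter between $\e/2$ and $\e$, with center $x'$. Then $\e^{\bar d/2}\|H\|_{L^2}$ is at most a constant times the integral of $[H]$ over this cube. Put $R=|x-x'|$. If $R\lesssim\e$, the bound at $x$ follows from coercivity.

Otherwise let $G$ be supported in $B(x,R/2)$, and let $v$ solve $\cB_S(v,\cdot)=\int_{\Omega_S}G\cdot\cD(\cdot)$. Then $v$ is a solution in $B(x',R/2)$, and Lemmas \ref{lem:ext} and \ref{lem:decay} give
\[
\Big|\int G\cdot\cD w\Big|=\Big|\int H\cdot\cD\tilde v\Big|\prec(\e/R)^{\bar d/2}\|H\|_{L^2}\|G\|_{L^2}.
\]
This bounds $\cD w$ in $L^2(B(x,R/2))$. Since $w$ is a solution in that ball, a second application of Lemma \ref{lem:decay} yields $[\cD w](x)\prec\Gamma(x-x')\,\e^{\bar d/2}\|H\|_{L^2}$.
\end{proof}

\subsection{Cumulants}
Fix a nonempty set $I$ of tagged particles, a bounded function $\psi_0(x_I)$ and a bounded vector field $\psi_1(x_I)$. For $B,S\supset I$ define $u_B$ and the cumulants $w_{I,S}$ by
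\[
\cB_B(u_B,v)=\int_{\Omega_B}(\psi_0v+\psi_1\cdot\nabla_Iv)\,d\mu,\qquad w_{I,S}=\sum_{I\subset B\subset S}(-1)^{|S\setminus B|}u_B\quad\text{on }\Omega_S .
\]
Let $1_{A,S}$ indicate that each particle of $S$ lies within $C\e$ of a particle of $A$. We take $C$ so large that $1_{A,S}=1$ within distance $\e$ of the support of $\Theta_{A,S}$.

\begin{lemma}[Cumulant bound]\label{lem:cum}
We have
\begin{gather}
[\cD w_{I,S}]\prec\Gamma*\Big(1_{I,S}[\psi_1]+\Gamma_1*(1_{I,S}[\psi_0])+\sum_{I\subset A\subsetneq S}1_{A,S}[\cD w_{I,A}]\Big),\label{rec}\\
\int[\cD w_{I,S}]\,dx_{S\setminus I}\prec\e^{d|S\setminus I|}\;\Gamma_0*\big([\psi_1]+\Gamma_1*[\psi_0]\big).\label{marg}
\end{gather}
\end{lemma}

\begin{proof}
Let $v\in H^1(\Omega_S)$. Test the equation for $u_B$ with $\tilde v$, keeping $x_{S\setminus B}$ fixed. Multiply by $\check\chi_{S\setminus B}$, integrate over $x_{S\setminus B}$ and sum over $B$. Since $u_B=\sum_{I\subset A\subset B}w_{I,A}$ on $\Omega_B$, we get
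\begin{equation}\label{ident}
\sum_{I\subset A\subset S}\int_{\T^S}\Theta_{A,S}\big(\lambda w_{I,A}\tilde v+\nabla w_{I,A}\cdot D\nabla\tilde v\big)d\mu=\int_{\T^S}\Theta_{I,S}(\psi_0\tilde v+\psi_1\cdot\nabla_I\tilde v)\,d\mu .
\end{equation}
The term $A=S$ is $\cB_S(w_{I,S},v)$. The term with $\psi_0$ has the form $\int g\tilde v\,dx$. It equals $\int(g_1\tilde v+\nabla g_1\cdot\nabla\tilde v)\,dx$ with $g_1=(1-\Delta)^{-1}g$, and $|g_1|+|\nabla g_1|\lesssim\Gamma_1*|g|$. Now Lemma \ref{lem:kernel} gives \eqref{rec}. Since $\int1_{A,S}\,dx_{S\setminus A}\lesssim\e^{d|S\setminus A|}$, estimate \eqref{marg} follows by induction on $|S|$.
\end{proof}

We need three applications of this lemma. Fix a truncation level $K$. A \emph{family} $F=(F_N)_{1\le N\le K}$ consists of symmetric functions of $N$ non-overlapping particles. For any configuration $X$ we write $F_A=F_{|A|}(X_A)$ and
\[
\hat F(X)=\sum_{A\subset X,\ 1\le|A|\le K}F_A .
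\]
By M\"obius inversion, prescribing $F$ is the same as prescribing $\hat F$ on configurations of at most $K$ particles. We say that $F$ has \emph{degree} $k$ if $F_N=0$ for $N<k$ and $\int[F_N]\prec\e^{d(N-k)}$ for $N\geq k$. We say that $F$ is \emph{local} if
\[
\sup_{x_1,\dots,x_l}\int[F_N]\,dx_{l+1}\cdots dx_N\prec\e^{d(N-l)}\qquad(1\le l\le N).
\]
Local families have degree one. We use the same words for gradients of families.

Define the family $\cP_tF$ by requiring $(\cP_tF)^{\wedge}=P_t\hat F$ on configurations of at most $K$ particles. Its $N$th component does not depend on $K\ge N$. A symmetric function $\psi$ on $\X^k$ is a family with a single component.

\begin{lemma}[Backward equation]\label{lem:back}
Let $\|\psi\|_{W^{1,\infty}(\X^k)}\le1$ and $w(t)=\cP_t\psi$. Then $w$, $\nabla w$ and $t^{1/2}\partial_tw$ have degree $k$, uniformly in $0<t\le T$. Moreover $|w_N|\lesssim1$.
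\end{lemma}

\begin{proof}
Take $|I|=k$, $\psi_0=0$ and $\psi_1=-D\nabla\psi$. Then $(\lambda-L_B)^{-1}\psi(x_I)=\lambda^{-1}(\psi+u_B)$, and so
\[
w_S(t)=\psi\,1_{|S|=k}+\sum_{I\subset S,\ |I|=k}\frac1{2\pi i}\int e^{\lambda t}\,w_{I,S}\,\frac{d\lambda}\lambda .
\]
The contour is the boundary of $\{|\lambda|\ge\max(1,1/t),\ |\arg\lambda|\le3\pi/4\}$. By \eqref{marg} we have $\int[\cD w_{I,S}]\prec\e^{d(|S|-k)}$, which gives the first assertion. The second follows from the maximum principle.
\end{proof}

\begin{lemma}[Potential of the diagonal]\label{lem:pot}
Let $a=d(|I|-1)-3>0$, $\e\le\ell\le1$ and $\omega_s=(\ell+\diam x_I)^{-s}$. Take $\lambda=1$, $\psi_0=\omega_{a+2}$ and $\psi_1=0$. Then $w_{I,I}\gtrsim\omega_a$, and the mean of $\int|w_{I,S}|\,dx_{S\setminus I}$ over $B(x_I,\e)$ is $\prec\e^{d|S\setminus I|}\omega_a(x_I)$.
\end{lemma}

\begin{proof}
Let $R=\ell+\diam x_I$. By \eqref{exit}, with probability at least $1/2$ the process stays in $B(x_I,R)$ for a time $cR^2$. This gives the lower bound.

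The diagonal of $\T^I$ has codimension $a+3$. Hence $\Gamma_1*\omega_{s+1}\lesssim\omega_s$ for $s\in\{a,a+1\}$, and $\Gamma_0*\omega_{a+1}\prec\omega_{a+1}$. Put $W=\int|\tilde w_{I,S}|\,dx_{S\setminus I}$. By \eqref{marg} and Lemma \ref{lem:ext}, the means of $W+|\nabla W|$ over balls of radius $\e$ are $\prec\e^{d|S\setminus I|}\omega_{a+1}$. We conclude with the pointwise inequality $W\lesssim\Gamma_1*(W+|\nabla W|)$.
\end{proof}

The third application concerns correctors. From now on
\[
\delta=\e^{1/(8d)} .
\]
Let $\lambda>0$ be comparable to $\delta^{-2}$, and let $\xi$ be a vector field on $\X$ with $\|\xi\|_{W^{1,\infty}}\lesssim1$. We also write $\xi$ for the field $(\xi(x_i))_i$ on configurations. Define the family $c$ by
\begin{equation}\label{corr}
\int_{\Omega_B}\big(\lambda\hat c\,v+(\xi+\nabla\hat c)\cdot D\nabla v\big)\,d\mu=0\qquad(v\in H^1(\Omega_B),\ |B|\le K).
\end{equation}
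Let $c^y$ be the corresponding family for $V=0$ and the constant field $\xi(y)$.

\begin{lemma}[Correctors]\label{lem:corr}
For every fixed $q$ there are functions $g_S$ such that
\begin{gather}
[\cD c_S]\prec g_S,\qquad[\cD(c_S-c_S^y)]\prec(\delta+|x-y|)\,g_S,\label{cg}\\
\sup_{x_B}\int(1+\diam x_S/\delta)^q\,g_S\,dx_{S\setminus B}\prec\e^{d|S\setminus B|}\qquad(\emptyset\ne B\subset S).\label{mixed}
\end{gather}
In particular, $c/\delta$ and $\nabla c$ are local.
\end{lemma}

\begin{proof}
Put $g_{\{i\}}=1$, and $g_S=\sum_{\emptyset\ne A\subsetneq S}\Gamma*(1_{A,S}g_A)$ for $|S|\ge2$. We have $c_S=\sum_{i\in S}w_{\{i\},S}$ with $\psi_0=0$ and $\psi_1=-D_i\xi(x_i)$. So \eqref{rec} gives the first bound in \eqref{cg}.

For the second, divide \eqref{ident} by the density of $\mu$ at $(y,\dots,y)$ and subtract the identity for the frozen data. The differences of the cumulants satisfy the frozen identity with right-hand side $\int H\cdot\cD\tilde v$, where $[H]\prec(\e+|x-y|)\sum_{\emptyset\ne A\subset S}1_{A,S}g_A$. We apply Lemma \ref{lem:kernel} with $q+1$ and argue by induction. Here we use $\Gamma*g_S\prec g_S$ and $\delta+|x'-y|\le(\delta+|x-y|)(1+|x-x'|/\delta)$.

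Convolution with $\Gamma$ increases the left-hand side of \eqref{mixed} by at most a logarithmic factor. So it suffices to estimate $1_{A,S}g_A$. Each particle of $S\setminus A$ is within $C\e$ of some particle of $A$, and we fix such a choice of partners. Let $B'\subset A$ consist of $B\cap A$ and the partners of the particles in $B\setminus A$. Integration over $S\setminus(A\cup B)$ gives a factor $\e^d$ per particle. By induction, so does integration over $A\setminus B'$. Each particle of $B'\setminus B$ is confined to a ball of radius $C\e$ about a fixed point, and also gives $\e^d$. These three sets partition $S\setminus B$.
\end{proof}

\section{Cluster expansion for the full particle system}\label{sec:full}

We now show that, up to any power of $\e$, the full dynamics is determined by subsystems of bounded size.

\begin{theorem}[Dynamical cluster expansion]\label{thm:cluster}
Assume \eqref{regime} and $\rho_N^{\rm in}\le(C_0n)^N$ for all $N$. For all $k$ and $Q$ there are $k_0$ and $K_1$ with the following properties.
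\begin{enumerate}
\item[(i)] The probability that $k_0$ spheres form a connected set at some time in $[0,T]$ is $\lesssim\e^Q$.
\item[(ii)] For $\psi$ and $w$ as in Lemma \ref{lem:back}, every fixed $K\ge K_1$ and all $t\le T$,
\[
\Big|\E\,\hat\psi(X(t))-\sum_{N=k}^K\frac1{N!}\int w_N(t)\,\rho_N^{\rm in}\Big|\lesssim\e^Q .
\]
\end{enumerate}
\end{theorem}

The proof uses a discretization in time. We set
\[
\vartheta=\frac\kappa{4d},\qquad\ell=\e^{1-2\vartheta},\qquad h=\e^{2-2\vartheta},
\]
so that $n\ell^d\le\e^{\kappa/2}$, $\e^dh^{-d/2}=\e^{\kappa/4}$ and $\ell^2/h=\e^{-2\vartheta}$. The \emph{$R$-clusters} of a configuration are the components of the graph that joins centers at distance at most $R$. The configuration is \emph{$R$-sparse} if every $R$-cluster has fewer than $k_0$ particles. We will choose $k_0$ first and $K$ afterwards.

\subsection{One time step}

\begin{lemma}\label{lem:step}
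Let $X$ be $\ell/2$-sparse, and let $F$ be a family that is bounded by a fixed power of $1/\e$. Except with probability $O(\e^\infty)$, no particle moves more than $\ell/8$ in time $h$. With $G(x)=h^{-d/2}e^{-c|x|^2/h}$ we have
\begin{gather}
\E_X|F_A(X(h))|\lesssim\int|F_A(y)|\prod_{i\in A}G(X_i-y_i)\,dy+O(\e^\infty),\qquad\sup_y\sum_iG(X_i-y)\lesssim h^{-d/2},\label{smooth}\\
\big|\E_X\hat F(X(h))-(\cP_hF)^\wedge(X)\big|\lesssim\sum_{N>K/k_0}h^{-dN/2}\int|F_N|+O(\e^\infty).\label{step}
\end{gather}
If $F_N=0$ for $N>K/k_0$, then \eqref{step} holds for every time $s\le h$.
\end{lemma}

\begin{proof}
Let each $\ell/2$-cluster evolve alone, driven by the given Brownian motions. By \eqref{exit}, all displacements up to time $h$ are at most $\ell/8$, except with probability $O(\e^\infty)$. In that case different clusters do not touch, and by pathwise uniqueness their union is the solution of \eqref{sde}. The same argument applies to each subset of $X$. Let $\bar A$ be the union of the clusters that meet $A$, so that $|\bar A|\le k_0|A|$. For $s\le h$ and $B\supset A$ we obtain, at the configuration $X$,
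\begin{equation}\label{loc}
\E_XF_A(X(s))=P_s^{\bar A}F_A+O(\e^\infty),\qquad P_s^BF_A=P_s^{B\cap\bar A}F_A+O(\e^\infty).
\end{equation}
The Gaussian bound now gives the first part of \eqref{smooth}. The second part holds because a ball of radius $\sqrt h$ contains fewer than $k_0$ centers.

Put $\Delta_{A,S}=\sum_{A\subset B\subset S}(-1)^{|S\setminus B|}P_s^BF_A$. Then
\[
(\cP_sF)_S=\sum_{A\subset S}\Delta_{A,S},\qquad P_s^{\bar A}F_A=\sum_{A\subset S\subset\bar A}\Delta_{A,S}.
\]
If $|S|\le K$ and $S\not\subset\bar A$, then $\Delta_{A,S}=O(\e^\infty)$ by \eqref{loc}. There are only polynomially many such sets. Up to $O(\e^\infty)$, the difference in \eqref{step} is therefore the sum of $\Delta_{A,S}$ over $A\subset S\subset\bar A$ with $|S|>K$. Such sets $S$ exist only if $|A|>K/k_0$, and their number is bounded for each $A$. For $s=h$, the Gaussian bound shows that $|\Delta_{A,S}|$ is at most a constant times the integral in \eqref{smooth}. Summing over $A$ gives \eqref{step}.
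\end{proof}

\subsection{Absence of large clusters}
Let $\tau$ be the first integer $j\ge0$ for which $X(jh)$ is not $\ell$-sparse. By Lemma \ref{lem:step}, an $\ell$-sparse configuration is still $\ell/2$-sparse after one step, except with probability $O(\e^\infty)$. All functions below are bounded by powers of $1/\e$, so we may disregard these exceptions.

\begin{lemma}[Lyapunov estimate]\label{lem:lyap}
For every $k_0\ge3$ we have $\PP(\tau\le T/h)\prec\e^{\kappa k_0/2-d-3}$.
\end{lemma}

\begin{proof}
A configuration that is not $\ell$-sparse contains $k_0$ particles of diameter at most $k_0\ell$. Hence $\PP(\tau=0)\lesssim n^{k_0}\ell^{d(k_0-1)}$, which is small enough.

Take $w_{I,S}$ and $a$ from Lemma \ref{lem:pot} with $|I|=k_0$, and set
\[
F_S=\sum_{I\subset S,\ |I|=k_0}w_{I,S},\qquad\Lambda(X)=\E_X\hat F(X(h)).
\]
Then $|F_N|\lesssim\ell^{-a-2}$ and $\int|F_N|\prec\e^{d(N-k_0)}$.

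Let $X$ be $\ell/2$-sparse. Since the displacements are at most $\ell/8$, the term $w_{I,I}$ contributes $\gtrsim\omega_a(X_I)$ to $\Lambda(X)$. For the terms $w_{I,S}$ with $|S|=N>k_0$, we use \eqref{smooth} and sum over $S\setminus I$. Averaging against $G$ changes $\omega_a$ by at most a constant factor, because $\sqrt h\le\ell$. By Lemma \ref{lem:pot}, these terms contribute in absolute value
\[
\prec(\e^dh^{-d/2})^{N-k_0}\,\omega_a(X_I)\le\e^{\kappa/4}\omega_a(X_I).
\]
The errors $O(\e^\infty)$ are absorbed because $\omega_a\gtrsim1$. Thus
\begin{equation}\label{pos}
\Lambda(X)\gtrsim\sum_{|I|=k_0}\omega_a(X_I)\ge0 .
\end{equation}

For at most $K$ particles we have $\hat F=(1-L)^{-1}\hat\omega_{a+2}$. Therefore
\[
e^{-h}\cP_hF=F-\int_0^he^{-s}\,\cP_s\omega_{a+2}\,ds .
\]
If $K\ge k_0^2$, the last statement of Lemma \ref{lem:step} gives $(\cP_s\omega_{a+2})^\wedge(X)\ge-O(\e^\infty)$. The right-hand side of \eqref{step} for $F$ is $\prec\e^{\kappa K/(4k_0)-dk_0}$. For large $K$ we conclude that $\Lambda\le e^h\hat F+\e^2$ on $\ell/2$-sparse configurations. If $X$ is $\ell$-sparse, we apply this to $X(h)$ and find
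\[
\E_X\Lambda(X(h))\le e^h\Lambda(X)+2\e^2 .
\]
Initially $\E[\Lambda(X(0));\tau\ge1]\lesssim1+\sum_Nn^N\int|F_N|\prec n^{k_0}$. There are at most $T\e^{-2}$ steps, and \eqref{pos} gives $\Lambda\gtrsim\ell^{-a}$ at step $\tau$. Optional stopping yields
\[
\PP(1\le\tau\le T/h)\prec n^{k_0}\ell^a=(n\ell^d)^{k_0}\ell^{-d-3}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:cluster}}
By Lemma \ref{lem:back}, $\int|w_N|\rho_N^{\rm in}\prec n^k\phi^{N-k}$. Choose $K_1\ge k$ such that this is $\lesssim\e^Q$ for each $N>K_1$. It then suffices to prove (ii) for a single $K\ge K_1$. Next choose $k_0$ such that
\begin{equation}\label{tau}
\PP(\tau\le T/h)\lesssim\e^{Q+dK_1+1}.
\end{equation}
Together with the displacement bound of Lemma \ref{lem:step}, this proves (i). Finally choose $K\ge kk_0$ so large that the right-hand side of \eqref{step} is $\lesssim\e^{Q+2}$ for $F=w(s)$, $s\le T$.

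Let $j_*=\lfloor t/h\rfloor$ and $\Phi_j=\hat w(t-jh)$. On $\ell/2$-sparse configurations,
\[
\Phi_j(X)=\E_X\Phi_{j+1}(X(h))+O(\e^{Q+2})\quad(j<j_*),\qquad\Phi_{j_*}(X)=\E_X\hat\psi(X(t-j_*h))+O(\e^\infty).
\]
By \eqref{smooth}, these identities also give $|\Phi_j(X)|\prec\e^{-dk}$ on such configurations. We sum them up to step $\min(\tau,j_*)$ and use \eqref{tau} and $|\hat\psi|\lesssim\e^{-dk}$. This gives
\[
\E\,\hat\psi(X(t))=\E[\Phi_0(X(0));\tau\ge1]+O(\e^Q).
\]
It remains to add the event $\tau=0$. The terms of $\Phi_0$ with $N\le K_1$ are $\lesssim\e^{-dK_1}$, so \eqref{tau} applies to them. The expected absolute value of the other terms is $\lesssim\e^Q$. \qed

\section{Gradient flow structure at every order}\label{sec:gf}

It remains to identify the sum in Theorem \ref{thm:cluster}. Until Section \ref{sec:end} we assume \eqref{regime} with some $\kappa>0$, and in addition $n\ge\e^{-1}$. We consider activities $z=e^{u-V}$ with $z\asymp n$ and $|\nabla u|\lesssim1$. We write $\hat u=\sum_iu(X_i)$, so that $z^{\otimes N}dx=e^{\hat u}d\mu$.

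\subsection{Covariances and the mean flux}

\begin{lemma}\label{lem:cov}
If $F$ has degree $k$ and $G$ is local, then $|\Cov_z(\hat F,\hat G)|\prec n^k$.
\end{lemma}

\begin{proof}
We expand in pairs of sets $A,A'$ of sizes $N,N'$. By the Cauchy--Schwarz inequality on balls of radius $\e$, we may replace $|F_A||G_{A'}|$ by $[F_A][G_{A'}]$ in the resulting integrals. Pairs that share $l\ge1$ particles contribute
\[
\prec n^{N+N'-l}\,\e^{d(N-k)}\,\e^{d(N'-l)}\le n^k .
\]
For disjoint pairs, \eqref{ursell} gives
\[
|\rho^z_{N+N'}-\rho^z_N\otimes\rho^z_{N'}|\lesssim n^{N+N'}\sum_{i\in A,\,j\in A'}e^{-|x_i-x_j|/(C\e)} .
\]
Integrating over $A'\setminus\{j\}$, then over $j$ and then over $A$ gives a contribution $\prec n^k\phi$.
\end{proof}

We will integrate by parts using equations that hold only for at most $K$ particles. This is justified as follows. Let $H$ be a sum of terms $\hat F$, $\hat F\hat G$ or $\nabla\hat F\cdot D(\xi+\nabla\hat G)$, where the first factor has degree $k$ and the second is local. Suppose that $\int\chi Hz^{\otimes N}=0$ for all $N\le K$. The function $s\mapsto\E_{sz}H$ is analytic for $|s|\le c/\phi$ and vanishes to order $K+1$ at zero. By \eqref{mayer} and the expansion in the last proof, it is $\prec\e^{-d(k+1)}$ on this disc. The Schwarz lemma gives
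\begin{equation}\label{schwarz}
|\E_zH|\prec\e^{-d(k+1)}\phi^{K+1}.
\end{equation}
For large $K$ this is smaller than any prescribed power of $\e$. We take $K$ large in terms of $\kappa$ and $k$, and write $\doteq$ for equality up to such errors.

Let $c$ be the corrector \eqref{corr}, and let $J=D(\xi+\nabla\hat c)$ be the corrected flux. For $V=0$, a constant activity $z$, and fields $\xi,\xi'$ that depend only on the color, define
\begin{equation}\label{mob}
\xi'\cdot\cM(z)\xi=\E_z[\xi'\cdot J]=\sum_{N\le K}\frac1{(N-1)!}\int\xi'(x_1)\cdot D_1\big(\xi(x_1)1_{N=1}+\nabla_1c_N\big)\,\rho_N^z .
\end{equation}
Reflections and permutations of the coordinates of $\T$ leave this expression invariant. Hence $\cM(z)$ is a $2\times2$ matrix acting on the color index.

Let $\theta$ be a standard mollifier at scale $\delta^2$. For $y\in\X$ put $\pi(y)=\sum_i\theta(X_i-y)$, where only particles with the color of $y$ are counted. Let $\bar\pi=\E_z\pi$.

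\begin{lemma}[Projection on the density]\label{lem:flux}
Let $F$ and $\nabla F$ have degree $k$. There is a function $f$ with $\|f\|_{W^{1,1}(\X)}\prec n^{k-1}$ such that
\begin{align}
\Big|\E_z[\nabla\hat F\cdot J]-\int_\T\nabla f(y)\cdot\cM(z(y))\,\xi(y)\,dy\Big|&\prec n^k\delta,\label{p1}\\
\Big|\Cov_z(\hat F,\hat v)-\int_\X f(y)\Cov_z(\pi(y),\hat v)\,dy\Big|&\prec n^k\delta\label{p2}
\end{align}
for every function $v$ on $\X$ with $|v|\lesssim1$.
\end{lemma}

\begin{proof}
\emph{Step 1: smoothing.} Let $\tilde F_N$ be the symmetrized extension of $F_N$, and let $F_N^\theta=\theta^{\otimes N}*\tilde F_N$. By Lemma \ref{lem:ext}, the families $F^\theta$, $\nabla F^\theta$ and $(F-F^\theta)/\delta^2$ have degree $k$. Write $\lambda\hat c+\nabla\hat u\cdot J=\hat R$. By Lemma \ref{lem:corr}, the family $\delta R$ is local. Testing \eqref{corr} with $e^{\hat u}$ and with $\hat Fe^{\hat u}$, and using \eqref{schwarz}, we get
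\[
\E_z\hat R\doteq0,\qquad\E_z[\nabla\hat F\cdot J]\doteq-\Cov_z(\hat F,\hat R).
\]
The same holds for $F^\theta$. By Lemma \ref{lem:cov}, replacing $F$ by $F^\theta$ therefore changes the first terms of \eqref{p1} and \eqref{p2} by $\prec n^k\delta$.

\emph{Step 2: linearization.} We have
\[
\hat F^\theta=\sum_N\frac1{N!}\int\tilde F_N\,\Pi_N\,dy,\qquad\Pi_N(y)=\sum_{i_1,\dots,i_N\text{ distinct}}\ \prod_l\theta(X_{i_l}-y_l).
\]
Put $\nu=n\delta^{2d}$. Since $n\ge\e^{-1}$, both $\nu^{-1/2}$ and $\sqrt n/\nu$ are at most $\delta$. By \eqref{ursell}, the $j$th cumulant of the random variable $\pi(y)$ is $\lesssim n^j\nu^{1-j}$. Hence $\pi(y)-\bar\pi(y)$ is $O(n\nu^{-1/2})$ in every $L^s$, $s<\infty$. The terms with coinciding indices show that $\Pi_N-\prod_l\pi(y_l)$ is $O(n^N/\nu)$ in $L^2$. The same bound applies to the largest change of $\Pi_N$ caused by omitting one particle. Define
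\[
f(y)=\sum_N\frac1{(N-1)!}\int\tilde F_N(y,y')\,\bar\pi^{\otimes(N-1)}(y')\,dy' .
\]
Then $\|f\|_{W^{1,1}}\prec n^{k-1}$. Expanding about $\bar\pi$, we see that $\hat F^\theta-\int f\pi$ is a constant plus a term of $L^2$ norm $\prec n^k/\nu$. The variance of $\hat v$ is $\prec n$, so \eqref{p2} follows.

\emph{Step 3: the flux.} Let $\Pi^{(i)}$ be $\Pi$ with particle $i$ omitted. Then
\[
\nabla\hat F^\theta\cdot J=\sum_N\frac1{(N-1)!}\int\nabla_1\tilde F_N(y,y')\cdot\sum_i\theta(X_i-y)J_i\;\Pi^{(i)}_{N-1}(y')\,dy\,dy' .
\]
By Lemma \ref{lem:corr} we have $\sum_i\theta(X_i-y)|J_i|\le\hat H$, where $H$ has degree one and $\delta^{2d}H$ is local. Lemma \ref{lem:cov} gives $\E_z\hat H^2\prec n^2$. So replacing $\Pi^{(i)}_{N-1}$ by $\bar\pi^{\otimes(N-1)}$ changes the expectation by $\prec n^k\nu^{-1/2}$. What remains is $\int\nabla f(y)\cdot\E_z\sum_i\theta(X_i-y)J_i\,dy$.

We write the last expectation in terms of correlation functions and freeze $\xi$, $c$ and $z$ at $y$. By \eqref{freeze}, \eqref{cg} and \eqref{mixed}, the error is $\prec n\delta$ uniformly in $y$. By translation invariance, the frozen value is $\cM(z(y))\xi(y)$.
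\end{proof}

\subsection{The mobility}
By \eqref{mayer} and Lemma \ref{lem:corr}, the matrix $\e^d\cM(\zz(\rho))$ is an analytic function of $\e^d\rho$ on a fixed complex neighborhood of zero. It is $\prec1$ there and vanishes at zero. Thus
\begin{equation}\label{Mexp}
\Big|\cM(\zz(\rho))-\sum_{j=0}^m\e^{dj}M_j^{\e,\lambda}(\rho)\Big|\prec n\phi^{m+1}\qquad(|\rho|\lesssim n),
\end{equation}
with homogeneous polynomials $M_j^{\e,\lambda}$ of degree $j+1$. They do not depend on $K>j$.

\begin{lemma}[Limit of the coefficients]\label{lem:mob}
There are matrices $M_j$ with the properties listed in the first paragraph of Theorem \ref{thm:main}, such that the coefficients of $M_j^{\e,\lambda}-M_j$ are $\prec\delta$.
\end{lemma}

\begin{proof}
\emph{Dependence on $\lambda$.} Let $V=0$, and let $z,\xi,\xi'$ be constant. Let $c'$ be the corrector of $\xi'$ for a second parameter $\lambda'\asymp\delta^{-2}$, and let $\cM'$ be the matrix \eqref{mob} for $\lambda'$. Apply \eqref{p1} to $F=c'$. Since $\int\nabla f=0$, we obtain
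\[
\big|\xi'\cdot\cM\xi-\E_z[(\xi'+\nabla\hat c')\cdot D(\xi+\nabla\hat c)]\big|\prec n\delta .
\]
Exchanging the roles of $c$ and $c'$ gives $|\cM-\cM'^{\top}|\prec n\delta$. We use this at $z=\zz(np)$ with $p\in[1,2]^2$ and $\phi\in[\phi_0,2\phi_0]$, where $\phi_0=\delta^{1/(m+1)}$. These values of $\phi$ satisfy our standing assumptions for some $\kappa>0$. By \eqref{Mexp} and the equivalence of norms on polynomials, the coefficients of $M_j^{\e,\lambda}-(M_j^{\e,\lambda'})^\top$ are $\prec\delta\phi_0^{-j}$. Since $m$ is arbitrary, they are $\prec\delta$. So $M_j^{\e,\lambda}$ is symmetric and independent of $\lambda$, up to errors $\prec\delta$.

\emph{Dependence on $\e$.} Let $\e'\in[\e/2,\e]$ and $\lambda'\e'^2=\lambda\e^2$. After rescaling, the problems for $(\e,\lambda)$ and $(\e',\lambda')$ differ only in the size of the torus. By \eqref{mayer} and \eqref{mob}, the correctors enter $M_j^{\e,\lambda}$ through finitely many integrals $\e^{-d(|S|-1)}\int\Theta_{A,S}\nabla_1c_A$. By translation invariance we may restrict $x_1$ to $B(0,\e)$ and divide by the volume of this ball. By \eqref{mixed}, configurations whose diameter exceeds a small constant contribute $O(\e^\infty)$. For each $B\subset A$, the difference of the two functions $\hat c$ is a solution in the ball of radius $1/10$ about the origin of $\T^B$, and it has bounded energy. By Lemma \ref{lem:decay}, its gradient is $O(\e^\infty)$ in $L^2$ on the ball of half that radius. Hence $M_j^{\e,\lambda}-M_j^{\e',\lambda'}=O(\e^\infty)$.

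Combining the two estimates and summing over dyadic values of $\e$, we find that $M_j^{\e,\lambda}$ converges at the stated rate to a symmetric limit $M_j$.

\emph{Positivity.} Every term in row $\sigma$ of \eqref{mob} contains the factor $z_\sigma$. So row $\sigma$ of $M_j$ is divisible by $\rho_\sigma$, and by symmetry the off-diagonal entries are divisible by $rb$. Together with the formula for $M_0$ below, this shows that $M^{(m)}$ is positive definite for small $\e^d(r+b)$.

\emph{The first two coefficients.} The corrector vanishes for a single particle and for two particles of the same color. The term $N=1$ of \eqref{mob} gives $M_0$. For a red particle at $x_1$ and a blue particle at $x_2$ we have $c_2=\Upsilon(y)$ with $y=x_1-x_2$, where
\[
\lambda\Upsilon=(D_r+D_b)\Delta\Upsilon\ \text{ for }|y|>\e_{br},\qquad y\cdot(\nabla\Upsilon+\xi_0)=0\ \text{ for }|y|=\e_{br},
\]
and $\xi_0=(D_r\xi_r-D_b\xi_b)/(D_r+D_b)$. As above, we may replace $\T$ by $\mathbb R^d$. Separation of variables shows that, as $\lambda\e^2\to0$, the values of $\Upsilon$ on the sphere are asymptotic to those of the dipole $\e_{br}^d\,\xi_0\cdot y/((d-1)|y|^d)$. The divergence theorem gives
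\[
\int\xi'\cdot D\nabla c_2=(D_r\xi'_r-D_b\xi'_b)\cdot\int_{|y|>\e_{br}}\nabla\Upsilon=-\frac{\alpha\,\e_{br}^d}{d-1}\,(D_r\xi'_r-D_b\xi'_b)\cdot\xi_0+o(\e^d).
\]
Multiplying by $rb$, we obtain the matrix $M_1$ of \eqref{M01}.
\end{proof}

\subsection{Propagation of local equilibrium}

\begin{lemma}\label{lem:cons}
Let $\rho=np$ solve \eqref{gfm} with $p(0)=p^0$, and let $\psi$ and $w$ be as in Lemma \ref{lem:back}. For $t\le T$,
\[
\Big|n^{-k}\,\E_{\zz(np^0)}\hat w(t)-\frac1{k!}\int\psi\,p(t)^{\otimes k}\Big|\prec\delta+\phi^{m+1}.
\]
\end{lemma}

\begin{proof}
For $0\le s<t$ put $z=\zz(\rho(s))=e^{u-V}$, $\xi=\nabla u$ and $\Phi=\hat w(t-s)$. Then
\begin{equation}\label{deriv}
\frac d{ds}\E_z\Phi=\Cov_z(\Phi,\partial_s\hat u)+\E_z\,\partial_s\Phi .
\end{equation}
Let $Y=-\partial_s\Phi+\xi\cdot D\nabla\Phi$. By Lemma \ref{lem:back}, $(t-s)^{1/2}Y$ is the sum over a family of degree $k$. For $N\le K$ particles we have $-\partial_s\Phi=L\Phi$, and hence
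\[
\int\chi\,(vY+\nabla v\cdot D\nabla\Phi)\,z^{\otimes N}=0\qquad(v\in H^1).
\]
We take $v=1$ and $v=\hat c$, and apply \eqref{schwarz} after multiplying by $(t-s)^{1/2}$. This gives $\E_zY\doteq0$ and $\E_z[\nabla\hat c\cdot D\nabla\Phi]\doteq-\Cov_z(Y,\hat c)$. Since $c/\delta$ is local, Lemma \ref{lem:cov} yields
\[
\big|\E_z\,\partial_s\Phi-\E_z[\nabla\Phi\cdot J]\big|\prec n^k\delta\,(t-s)^{-1/2}.
\]
Now apply Lemma \ref{lem:flux} with $F=w(t-s)$ and $v=\partial_su$, and note that $\Cov_z(\pi,\partial_s\hat u)=\partial_s\bar\pi$. Up to an error $\prec n^k\delta(t-s)^{-1/2}$, the right-hand side of \eqref{deriv} equals
\begin{equation}\label{weak}
\int f\,\partial_s\bar\pi+\int\nabla f\cdot\cM(z)\nabla u .
\end{equation}
Differentiating \eqref{mayer} and freezing $z$ and $\partial_sz$ as in \eqref{freeze} gives $|\partial_s\bar\pi-\partial_s\rho|\lesssim n\delta^2$. The virial series gives $|\nabla u-\nabla E^{(m)\prime}(\rho)|\lesssim\phi^{m+1}$. By \eqref{Mexp} and Lemma \ref{lem:mob}, $|\cM(z)-M^{(m)}(\rho)|\prec n(\delta+\phi^{m+1})$. After these replacements \eqref{weak} vanishes, because it is the weak form of \eqref{gfm} tested with $f$. Hence \eqref{weak} is $\prec n^k(\delta+\phi^{m+1})$.

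We integrate \eqref{deriv} from $0$ to $t$. At $s=t$ we have $\Phi=\hat\psi$. By \eqref{ursell} and \eqref{freeze}, $\E_z\hat\psi=\frac1{k!}\int\psi\,\rho(t)^{\otimes k}+O(n^k\e)$.
\end{proof}

\subsection{Proof of the main result}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The matrices $M_j$ are those of Lemma \ref{lem:mob}. Let $\psi$ be as in Lemma \ref{lem:back}, let $K$ be large, and consider
\[
\mathcal A(\phi)=n^{-k}\,\E_{\zz(np^0)}\hat w(t),\qquad n=\phi\,\e^{-d}.
\]
The family $w$ does not depend on $\phi$. By \eqref{mayer} and Lemma \ref{lem:back}, $\mathcal A$ is analytic and $\prec1$ on a fixed complex disc. Let $\mathcal A_j$ be its Taylor coefficients. Let $\mathcal A^*_j$ be the $j$th Taylor coefficient in $\phi$ of $\frac1{k!}\int\psi\,p(t)^{\otimes k}$, for any of the systems of order at least $j$.

Define $m'$ by $m'+1=10(m+1)$, and put $\phi_0=\delta^{1/(m'+1)}$. Lemma \ref{lem:cons} at order $m'$ shows that the polynomial $\sum_{j\le m'}(\mathcal A_j-\mathcal A_j^*)\phi^j$ is $\prec\delta$ on $[\phi_0,2\phi_0]$. So its coefficients are $\prec\delta\phi_0^{-j}$. For $j\le m+1$ this is at most $\delta^{9/10}$, and hence
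\[
|\mathcal A_j-\mathcal A_j^*|\lesssim\e^{1/(10d)}\qquad(j\le m+1).
\]
These coefficients do not depend on $n$, so we may now return to the whole range \eqref{regime}. The Taylor remainder of $\mathcal A$ after order $m+1$ is $\prec\phi^{m+2}$. As $\phi\le\e^\kappa$, it is $\lesssim\phi^{m+1}$. We apply Theorem \ref{thm:cluster} with $Q=d(m+1)$, so that $\e^Q\le\phi^{m+1}$. This gives
\begin{equation}\label{final}
\Big|n^{-k}\,\E\,\hat\psi(X(t))-\frac1{k!}\int\psi\,p(t)^{\otimes k}\Big|\lesssim|\mathcal A_0-\mathcal A_0^*|+\phi\,\e^{1/(10d)}+\phi^{m+1}.
\end{equation}
For $k=1$, both $\mathcal A_0$ and $\mathcal A_0^*$ equal $\int p^0P_t\psi$, where $P_t$ is the semigroup of a single particle. This proves \eqref{mean}.

For \eqref{lln}, first take the solution of order $2m+1$. Expand the square and apply \eqref{final} to $\psi$ and to $\psi\otimes\psi$; the diagonal terms contribute $O(1/n)$. This solution differs from the one of order $m$ by $O(\phi^{m+1})$, which completes the proof.
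\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{thm:cluster} with $k=1$ to the given law and to the Gibbs state with activity $\zz(np^0)$. By \eqref{mayer} and \eqref{freeze}, the latter also satisfies the hypotheses of the corollary. By Lemma \ref{lem:back}, the terms $N=1,2$ of the two expansions differ by $\prec n\phi\e^\kappa$, and the terms $N\ge3$ are $\prec n\phi^2\le n\phi\e^\kappa$. Now use \eqref{mean} with $m=1$.
\end{proof}

\section{Conclusion}
We have shown that the cross-diffusion system of Bruna and Chapman gives the correct first-order description of a dilute mixture of Brownian hard spheres, also far from equilibrium. It is the first member of a hierarchy of asymptotic gradient flows that approximate the particle system to every order. The entropy of this hierarchy is the virial series of the free energy. Its mobility is symmetric, and the coefficient $M_j$ is determined by Neumann problems for at most $j+1$ spheres. In particular, the term that was added in \cite{BBRW} to restore the gradient flow structure does occur in the dynamics at second order, together with the contributions of $M_2$ and $e_2$.

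The results are restricted to the torus and to bounded time intervals. They do not cover a volume fraction that stays fixed as $\e\to0$. Our constants depend on the number of particles in a subsystem, and this number has to grow as $\kappa\to0$. For the same reason we do not claim that the series for the mobility converges. Proving this, and with it the hydrodynamic limit of the mixture at fixed volume fraction, is the natural next problem.

\end{document}
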